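\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The singular set of a smooth implosion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the set on which a smooth solution of the isentropic compressible Euler equations implodes. In three dimensions, the points of asymptotically self-similar implosion always lie on countably many Lipschitz curves. No symmetry is assumed. In the other direction, suppose that the planar equations have a smooth radial imploding profile, as Merle, Rapha\"el, Rodnianski and Szeftel showed for all but countably many adiabatic exponents. Then \emph{every} nonempty closed subset of \emph{every} smooth knot or link is exactly the singular set, at the first blow-up time, of a solution whose initial data are smooth, free of vacuum and constant outside a ball. Density, velocity and vorticity blow up on this set, and no shock forms. The examples include Cantor sets of every dimension up to one, and point implosions with two different length scales. In $\R^n$ the sharp bound on the dimension is $n-2$.
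\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the geometry of singularities of the isentropic Euler system in $\R^n$,
\begin{equation}\label{eq:euler}
\begin{split}
\p_t(\rho u)+\dv(\rho u\otimes u)+\nabla\big(\tfrac1\gamma\rho^\gamma\big)&=0\,,\\
\p_t\rho+\dv(\rho u)&=0\,,
\end{split}
\end{equation}
with velocity $u$, density $\rho>0$ and adiabatic exponent $\gamma>1$. Put $\alpha=\frac{\gamma-1}2$ and $\sigma=\rho^\alpha/\alpha$. For classical solutions, \eqref{eq:euler} is equivalent to the following system for $V=(u,\sigma)$:
\begin{equation}\label{eq:sym}
E(V):=\begin{pmatrix}\p_tu+u\cdot\nabla u+\alpha\sigma\nabla\sigma\\ \p_t\sigma+u\cdot\nabla\sigma+\alpha\sigma\dv u\end{pmatrix}=\p_tV+\sum_{j=1}^nA_j(V)\p_jV=0\,.
\end{equation}
The matrices $A_j(V)$ are symmetric and linear in $V$. Smooth data therefore give a smooth local solution in both time directions \cite{Majda}.

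\subsection{Background}

\subsubsection{Shocks and implosions}

Smooth solutions of \eqref{eq:euler} can break down in finite time \cite{Sideris}. The familiar mechanism is a shock, where the gradient becomes infinite while the solution stays bounded; see \cite{ChMi,BSV} and the references there. At an implosion the density itself becomes infinite. Guderley's example \cite{Guderley} contains a converging shock from the start.

The first implosions from smooth data are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2}. Their profiles are radial and self-similar, and countably many values of $\gamma$ are left out. Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} constructed three-dimensional profiles for every $\gamma>1$, and blow-up for the Navier--Stokes equations with density constant at infinity. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} allowed non-radial perturbations. Chen, Cialdea, Shkoller and Vicol \cite{CCSV} obtained blow-up of the vorticity in the plane. All of these solutions implode at one point, around which they are asymptotically radial.

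Chen \cite{Chen} lifted the planar solution of \cite{CCSV} to an axisymmetric flow in $\R^n$. It implodes on a round sphere $S^{n-2}$, which is a circle when $n=3$. His result is the closest to ours, and it is the only example we know of a smooth isentropic implosion on an infinite set. The symmetry is essential to the proof, since it makes the problem two-dimensional and leaves finitely many unstable modes.

More recently, Chen, Shkoller and Vicol \cite{CSV} found non-isentropic implosions, and Cicortas, Rodnianski and Sandine \cite{CRS} proved that the known isentropic profiles are unstable to shock formation. Both \cite{BCG} and \cite{CCSV} raise the problem of classifying the singularities that smooth data can produce.

\subsubsection{Blow-up sets for other equations}

For several other equations the size of the singular set is well understood. Upper bounds were proved by Vel\'azquez \cite{Vel} for the semilinear heat equation, and by White \cite{White} and Colding and Minicozzi \cite{CM} for mean curvature flow. For focusing wave equations, Kichenassamy and Littman \cite{KL} prescribed the blow-up surface, and Cazenave, Martel and Zhao \cite{CMZ} prescribed an arbitrary compact blow-up set. These two constructions rest on an ODE that blows up, and the Euler equations have no such mechanism.

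We address the two corresponding questions for \eqref{eq:euler}.
\begin{enumerate}
\item Without any symmetry, on which sets can a smooth gas implode?
\item How large can such a set be?
\end{enumerate}

\subsection{Main results}

The construction starts from a radial profile in a lower dimension $d$. We write $\zeta=|y|$.

\begin{definition}\label{def:profile}
Let $d\ge2$ and $1<r<2$. A \emph{radial profile} in dimension $d$ with exponent $r$ is a smooth vector field $U(\zeta)y/\zeta$ and a smooth function $S(\zeta)>0$ on $\R^d$ with the following properties.
\begin{enumerate}
\item With $\tau=T-t$, the pair
\begin{equation}\label{eq:ss}
(\bar u,\bar\sigma)(x,\tau)=\tfrac1r\,\tau^{\frac1r-1}\Big(U(\zeta)\frac y\zeta,\ S(\zeta)\Big),\qquad y=\frac{x}{\tau^{1/r}},
\end{equation}
solves \eqref{eq:sym} in $\R^d$.
\item $|U|+S=o(\zeta)$ as $\zeta\to\infty$.
\item The function $\zeta+U-\alpha S$ has exactly one zero $\zeta_s>0$, and this zero is simple.
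\end{enumerate}
\end{definition}

We use two existence results.
\begin{itemize}
\item For $d=3$, a radial profile exists for every $\gamma>1$. This is \cite[Theorem 1.1]{BCG}. For property 3 and the bound $r<2$, see Remark 2.6, Proposition 3.1 and Appendix A of that paper.
\item For $d=2$, a radial profile exists for every $\gamma>1$ outside a countable set. This is \cite[Theorem 1.2 and Corollary 1.3]{MRRS1}, in the form given in \cite[Theorem 2.1 and Lemma 2.2]{CCSV}. The exceptional set is described by the zeros of an analytic function, whose non-triviality is checked numerically in \cite{MRRS1}.
\end{itemize}
Nothing beyond Definition \ref{def:profile} is used in our proofs.

\begin{theorem}\label{th:3D}
Let $\gamma>1$ admit a radial profile in dimension two, with exponent $r$. Let $K$ be a nonempty closed subset of a smooth knot or link in $\R^3$. Then there are $T>0$ and a solution $(u,\rho)$ of \eqref{eq:euler} with the following properties.
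\begin{enumerate}
\item It is $C^\infty$ on $([0,T]\times\R^3)\setminus(\{T\}\times K)$.
\item The density is bounded below by a positive constant, and $(u,\rho)=(0,1)$ outside a fixed ball.
\item For every $p\in K$, the velocity is unbounded near $(T,p)$, and as $t\to T$,
\[
\rho(t,p)\approx|\curl u(t,p)|\approx(T-t)^{-\frac{r-1}{\alpha r}}\,.
\]
\end{enumerate}
\end{theorem}

This is a special case of a more precise statement. Let $M\subset\R^n$ be a compact smooth submanifold without boundary, of codimension $d<n$. Assume that its normal bundle has a smooth orthonormal frame $e_1,\dots,e_d$. For small $x_0>0$, the formula
\[
X=z+\sum_{i=1}^dx_ie_i(z),\qquad z\in M,\quad |x|\le x_0,
\]
gives coordinates on a tube around $M$. Let $b:M\to\R^m$ be any smooth map whose zero set $K$ is nonempty. In the tube, for $t\le T$, we set
\begin{equation}\label{eq:tau}
\tau=T-t+|b(z)|^2\,.
\end{equation}
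We regard $\bar u(x,\tau)$ as the vector $\sum_i\bar u_i(x,\tau)e_i(z)$ of $\R^n$, and put $\bar\rho=(\alpha\bar\sigma)^{1/\alpha}$.

\begin{theorem}\label{th:general}
Fix a radial profile in dimension $d$, and $M$, $b$, $K$ as above. There are $T,\delta_0>0$ and a solution of \eqref{eq:euler} which is $C^\infty$ on $([0,T]\times\R^n)\setminus(\{T\}\times K)$, has $\inf\rho>0$, equals $(0,1)$ outside a fixed ball, and satisfies in the tube
\begin{equation}\label{eq:asym}
|u-\bar u(x,\tau)|+|\sigma-\bar\sigma(x,\tau)|\les\big(|x|+\tau^{1/r}\big)^{\delta_0}\,\bar\sigma(x,\tau)\,.
\end{equation}
The solution can be taken irrotational. If $d=2$ and $\omega_0\in\R$, it can instead be chosen so that its vorticity two-form $\omega$ satisfies
\begin{equation}\label{eq:vort}
|\omega-\omega_0\,\bar\rho(x,\tau)\,e_1\wedge e_2|\les\big(|x|+\tau^{1/r}\big)^{\delta_0}\,\bar\rho(x,\tau)\,.
\end{equation}
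\end{theorem}

We turn to the second question.

\begin{definition}\label{def:point}
Let $V=(u,\sigma)$ be a $C^1$ solution of \eqref{eq:sym} on $[0,T)\times\R^n$ with $\sigma>0$. We call $p\in\R^n$ a \emph{self-similar implosion point} if there are $r>1$ and $Q=(Q_u,Q_\sigma)\in C^1(\R^n)$, with $Q_\sigma>0$ and $|Q(y)|=o(|y|)$ at infinity, such that
\[
(T-t)^{1-\frac1r}\,V\big(t,p+(T-t)^{\frac1r}y\big)\longrightarrow Q(y)\quad\text{as }t\to T,
\]
locally uniformly in $y$. We write $\Sigma$ for the set of these points. Let $L(Q)$ be the largest linear subspace along which $Q$ is translation invariant, and let $\Sigma_k$ be the set of $p\in\Sigma$ with $\dim L(Q)\le k$.
\end{definition}

Here $r$ and $Q$ may depend on $p$, and $Q$ need not have any symmetry. No rate of convergence and no uniformity in $p$ is assumed.

\begin{theorem}\label{th:upper}
Let $n\ge2$ and let $V$ be as in Definition \ref{def:point}. Then $\Sigma=\Sigma_{n-2}$, and each $\Sigma_k$ is contained in countably many Lipschitz graphs of dimension at most $k$. In particular, if $n=3$, then $\Sigma$ lies on countably many Lipschitz curves.
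\end{theorem}

\begin{corollary}\label{cor:dim}
Let $n\ge3$ and let $\gamma$ admit a radial profile in dimension two. Then the Hausdorff dimensions of the sets $\Sigma$ that arise from smooth non-vacuum data are exactly the numbers in $[0,n-2]$. If $n\ge4$, all numbers in $[0,n-3]$ arise for every $\gamma>1$.
\end{corollary}

\begin{remark}
Theorem \ref{th:general} is new even when $K$ is a single point $p$. For an integer $k\ge1$, take $b(z)=(z-p)^{\otimes k}$. The final density then satisfies
\[
\rho(T,X)\approx\big(|x|+|z-p|^{2k/r}\big)^{-\frac{r-1}{\alpha}}\,.
\]
The imploding core has width $(T-t)^{1/r}$ and the much greater length $(T-t)^{1/(2k)}$. Each planar profile thus gives infinitely many types of point implosion in $\R^3$, none of them asymptotically spherical.
\end{remark}

\begin{remark}\label{rem:limits}
The results have three limitations.
\begin{enumerate}
\item We prove no stability statement, whereas \cite{Chen} obtains a set of finite codimension within the axisymmetric class.
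\item Theorem \ref{th:upper} concerns only asymptotically self-similar implosions, and a gap remains between its Lipschitz curves and the smooth curves of Theorem \ref{th:3D}.
\item The construction does not extend to the Navier--Stokes equations in $\R^3$. Viscosity is of lower order only if $r>\frac{2\gamma}{\gamma+1}$ \cite{MRRS2,BCG}, and \eqref{eq:sonic} below shows that no radial profile with $d=2$ satisfies this.
\end{enumerate}
\end{remark}

\subsection{Expansion along the singular set}

Each normal section of the tube carries a copy of \eqref{eq:ss}, scheduled to implode at time $T+|b(z)|^2$. Every section has its own unstable modes, so a stability argument with finitely many parameters is not available. We build instead an expansion that solves the equations to infinite order at $\{T\}\times K$.

A derivative across $M$ costs a factor $\tau^{-1/r}$. A derivative along $M$ appears to cost more, namely $\tau^{-1}$, because the scheduled time depends on $z$. However, it brings down a factor $b$, and $|b|\le\tau^{1/2}$ for $t\le T$. Its true cost is $\tau^{-1/2}$. Since $r<2$, the sections decouple at leading order.

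At each later order we solve the linearized equations around \eqref{eq:ss}, with a solution that is smooth on the axis, across the sonic cone and up to the final time. Unknown eigenvalues of the profile only produce powers of a logarithm, so no spectral information is needed. This treatment of resonances is modelled on the work of Shao, Wei and Zhang \cite{SWZ} on radial blow-up for the defocusing wave equation.

\subsection{From the expansion to a solution}

We remove the remaining error by solving backwards from times that tend to $T$, following an idea that goes back to Merle \cite{Merle}; see also \cite{CMZ,SWZ}. The error is flat at the singular set but not on the whole slice $t=T$, and the sound speed is unbounded. We handle both facts with a weight that vanishes only on $\{T\}\times K$ and has acoustically spacelike level sets. A large negative power of this weight absorbs every term of the energy estimate.

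Theorem \ref{th:upper} is a dimension reduction in the spirit of \cite{White}. It uses no monotonicity formula. Two nearby centers force a symmetry of the profile, and positivity of the density makes that symmetry a translation.

\subsection{Organization of the paper}

Section \ref{sec:linear} treats the profile and its linearization. Section \ref{sec:formal} constructs the approximate solution. Section \ref{sec:exact} proves Theorems \ref{th:general} and \ref{th:3D}. Section \ref{sec:upper} proves Theorem \ref{th:upper} and Corollary \ref{cor:dim}. Appendix \ref{sec:aux} contains a lemma on singular ODEs.

\section{The profile and its linearization}\label{sec:linear}

In this section $\tau$ is an independent variable and $\p_t=-\p_\tau$. Let
\[
\Omega=(\R^d\times[0,\infty))\setminus\{(0,0)\}\,.
\]
Smoothness on $\Omega$ includes smoothness up to $\tau=0$. A function $F(x,\tau)$ has \emph{degree} $\mu$ if $F(\theta x,\theta^r\tau)=\theta^\mu F(x,\tau)$ for all $\theta>0$. Define $\ell>0$ on $\Omega$ by
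\[
|x|^2\ell^{-2}+\tau\ell^{-r}=1\,.
\]
Then $\ell$ is smooth, radial in $x$ and of degree one. Moreover $|x|\le\ell$, $\tau\le\ell^r$ and $\ell\approx|x|+\tau^{1/r}$.

\subsection{The profile up to the final time}

Put $W=\zeta+U$. Property 1 of Definition \ref{def:profile} reads
\begin{equation}\label{eq:ode}
(r-1)U+WU'+\alpha SS'=0\,,\qquad (r-1)S+WS'+\alpha S\Big(U'+\frac{d-1}\zeta U\Big)=0\,.
\end{equation}

\begin{lemma}\label{lem:profile}
Let $\kappa=1-\frac{r-1}{\alpha d}$.
\begin{enumerate}
\item The pair $(\bar u,\bar\sigma)$ extends smoothly to $\Omega$, has degree $1-r$, and $\bar\sigma\approx\ell^{1-r}$.
\item The function $W/\zeta$ is positive on $[0,\infty)$ and equals $\kappa$ at $0$.
\item We have $\kappa>1/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(a,s)=(U,S)/\zeta$, and let a dot denote $\zeta\frac d{d\zeta}$. Then
\[
(1+a)\dot a+\alpha s\dot s=-ra-a^2-\alpha s^2,\qquad (1+a)\dot s+\alpha s\dot a=-rs-(1+\alpha d)as\,.
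\]
Near $(0,0)$ this has the form $(\dot a,\dot s)=-r(a,s)+N(a,s)$. Here $N$ is analytic and vanishes to second order, and its second component is divisible by $s$. Since $(a,s)\to0$, it decays like some power of $\zeta$. Inserting this bound gives $|(a,s)|\les\zeta^{-r}$.

Put $\eta=\zeta^{-r}=\tau/|x|^r$ and $(a,s)=\eta v(\eta)$. The bounded function $v$ solves $v'=-N(\eta v)/(r\eta^2)$, whose right-hand side is smooth at $\eta=0$. So $v$ is smooth up to $\eta=0$. Its second component solves a homogeneous linear equation, so $v_2(0)>0$. Item 1 follows from
\[
\bar u=\tfrac1r|x|^{-r}x\,v_1(\eta),\qquad\bar\sigma=\tfrac1r|x|^{1-r}v_2(\eta)\,.
\]

At $\zeta_s$ we have $W=\alpha S$. Subtract the two equations \eqref{eq:ode} there and put $c=\alpha S(\zeta_s)/\zeta_s>0$. We get
\[
(r-1)c/\alpha=(1-c)\big((d-1)c-(r-1)\big)\,.
\]
Since $r-1<d-1$, this forces $c<1$. Rearranging,
\begin{equation}\label{eq:sonic}
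\frac{d-1}{r-1}=\frac1{\alpha(1-c)}+\frac1c>\frac1\alpha+1\,.
\end{equation}
In particular $(r-1)/\alpha<d-1$, which is item 3. Finally, the second equation of \eqref{eq:ode} integrates to
\begin{equation}\label{eq:mass}
\zeta^{d-1}WS^{1/\alpha}=d\kappa\int_0^\zeta S(\theta)^{1/\alpha}\theta^{d-1}\,d\theta\,,
\end{equation}
which gives item 2.
\end{proof}

Let $\bar h=\frac\alpha2\bar\sigma^2$ be the enthalpy and $B=\bar h+\frac12|\bar u|^2$. The matrix $\nabla\bar u$ is symmetric, and the momentum equation says $\p_\tau\bar u=\nabla B$. Together with homogeneity, this shows that
\begin{equation}\label{eq:phibar}
\bar\phi=\frac{x\cdot\bar u+r\tau B}{2-r}\qquad\text{satisfies}\qquad\nabla\bar\phi=\bar u,\quad \p_\tau\bar\phi=B\,.
\end{equation}
The potential $\bar\phi$ is smooth on $\Omega$, radial and of degree $2-r$. We define the transport and wave operators
\[
\mc D=-\p_\tau+\bar u\cdot\nabla,\qquad \mc L=\mc D^2+2\alpha(\dv\bar u)\mc D-2\alpha\bar h\Delta-\nabla\bar h\cdot\nabla\,.
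\]

When $d=2$ we also need particle labels. Set
\[
\bar\lambda=(\bar\lambda_1,\bar\lambda_2)=x\,\Big(\frac{\bar\rho\,W}{\kappa\zeta}\Big)^{1/2}.
\]
By Lemma \ref{lem:profile}, and because $W/\zeta=1+\eta v_1$, this map is smooth on $\Omega$. It has degree $\kappa$. By \eqref{eq:mass}, $\pi|\bar\lambda|^2$ is the mass of the disc of radius $|x|$. This mass and the direction of $x$ are constant along particle paths. Hence
\begin{equation}\label{eq:labels}
\mc D\bar\lambda=0,\qquad\det\nabla\bar\lambda=\bar\rho\,.
\end{equation}

\subsection{Solving the linearized equations}

For $\mu\in\R$, let $\mc H^\mu$ be the real span of the functions
\[
Y(x)\,G(x,\tau)\,(\log\ell)^j,
\]
where $j\ge0$, $Y$ is a homogeneous harmonic polynomial of some degree $m$, and $G$ is smooth on $\Omega$, radial in $x$ and of degree $\mu-m$.

Every homogeneous polynomial is a sum of terms $|x|^{2i}Y$ with $Y$ harmonic. The gradient of a smooth radial function is $x$ times a smooth radial function. Therefore
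\[
\mc H^\mu\,\mc H^{\mu'}\subset\mc H^{\mu+\mu'},\qquad\p_{x_i}\mc H^\mu\subset\mc H^{\mu-1},\qquad\p_\tau\mc H^\mu\subset\mc H^{\mu-r}.
\]

\begin{proposition}\label{prop:onto}
For every $\mu\in\R$, the maps $\mc L:\mc H^\mu\to\mc H^{\mu-2r}$ and $\mc D:\mc H^\mu\to\mc H^{\mu-r}$ are onto.
\end{proposition}

\begin{proof}
We begin with $\mc L$. Fix a nonzero $Y$ of degree $m$ and a smooth radial $H$ of degree zero. We will find smooth radial functions $G_\nu$ on $\Omega$, of degree $\nu\in\C$ and meromorphic in $\nu$, such that
\begin{equation}\label{eq:family}
\mc L(YG_\nu)=Y\ell^{\nu-2r}H\,.
\end{equation}
This suffices. Indeed, let $\nu_0=\mu-m$ and
\[
G=\Res_{\nu=\nu_0}\frac{j!\,G_\nu}{(\nu-\nu_0)^{j+1}}\,.
\]
Then $\mc L(YG)=Y\ell^{\nu_0-2r}H(\log\ell)^j$. Since $\ell^{-\nu}G_\nu$ has degree zero, $G$ is a polynomial in $\log\ell$ with coefficients of degree $\nu_0$. So the real part of $YG$ lies in $\mc H^\mu$.

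\smallskip
\textbf{Step 1: reduction to an ODE.} For $\tau>0$ write $G_\nu=\tau^{\nu/r}f(\zeta)$. Smoothness at $x=0$ means that $f$ is smooth and even. We have
\begin{equation}\label{eq:Dode}
\mc D(YG_\nu)=\tfrac1r\,Y\tau^{\frac\nu r-1}\big(Wf'+(mU/\zeta-\nu)f\big)\,.
\end{equation}
Thus \eqref{eq:family} becomes $a_2f''+a_1f'+a_0f=g$, with
\[
a_2=W^2-\alpha^2S^2,\qquad a_1=-2\nu W-\frac{d-1+2m}\zeta\,\alpha^2S^2+\tilde a_1\,.
\]
Here $\tilde a_1$ is smooth, odd and independent of $\nu$. The functions $a_0$ and $g$ are smooth and even in $\zeta$, and entire in $\nu$. Since $W+\alpha S>0$, the only singular points in $[0,\infty)$ are $0$ and $\zeta_s$.

Near $\tau=0$ write instead $G_\nu=|x|^\nu F(\eta)$. The equation for $F$ has coefficients that are smooth up to $\eta=0$. Derivatives in $x$ act on $F$ through $\eta\frac d{d\eta}$, so the coefficient of $F''$ is $1+O(\eta)$. Hence $\eta=0$ is a regular point, and any solution on $(\zeta_s,\infty)$ extends smoothly to $\tau=0$, with meromorphic dependence preserved. It remains to find a meromorphic family of smooth even solutions on $|\zeta|\le2\zeta_s$.

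\smallskip
\textbf{Step 2: the two singular points.} We apply Lemma \ref{lem:fuchs} to the system for $(f,f')$.

On $|\zeta|\le\zeta_s/2$ we multiply the system by $\zeta$. Its matrix at the origin is $\operatorname{diag}(0,-(d-1+2m))$, and its forcing vanishes there. So we may prescribe $(f,f')(0)=(c,0)$ for any $c$. The resulting solutions are even, by uniqueness. We obtain a solution $p_0$ of the inhomogeneous equation, and a solution $f_0$ of the homogeneous equation with $f_0(0)=1$.

On $[\zeta_s/2,2\zeta_s]$ we multiply by $\zeta-\zeta_s$. The zero of $a_2$ is simple, and the matrix at $\zeta_s$ has eigenvalues $0$ and $-a_1(\zeta_s)/a_2'(\zeta_s)$. The latter is a nonconstant affine function of $\nu$, because $W(\zeta_s)>0$. So we may prescribe $f=c$ and $f'=(g-a_0c)/a_1$ at $\zeta_s$. We obtain an inhomogeneous solution $p_s$, and a homogeneous solution $f_s$ with $f_s(\zeta_s)=1$.

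All four solutions are meromorphic in $\nu$. If the Wronskian of $f_0$ and $f_s$ at $\zeta_s/2$ is not identically zero in $\nu$, there are meromorphic $c_0,c_s$ for which $p_0+c_0f_0$ and $p_s+c_sf_s$ have the same Cauchy data at $\zeta_s/2$. This gives the required family.

\smallskip
\textbf{Step 3: the Wronskian.} Suppose that it vanishes identically. Then, for all real $\nu$ outside a discrete set, $f_0$ continues smoothly across $\zeta_s$. So $\psi=Y\tau^{\nu/r}f_0$ is a smooth nonzero solution of $\mc L\psi=0$ in the cone $|x|\le\zeta_s\tau^{1/r}$. The functions $v=\nabla\psi$ and $s=-\mc D\psi/(\alpha\bar\sigma)$ satisfy
\[
\mc Dv+\alpha\bar\sigma\nabla s=-v\cdot\nabla\bar u-\alpha s\nabla\bar\sigma,\qquad \mc Ds+\alpha\bar\sigma\dv v=-v\cdot\nabla\bar\sigma-\alpha s\dv\bar u\,.
\]
With $e=|v|^2+s^2$, it follows that
\[
\p_te+\dv(\bar ue+2\alpha\bar\sigma sv)\le Ce/\tau,
\]
where $C$ depends only on the profile.

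The boundary of the cone has radial velocity $\bar u\cdot\frac x{|x|}-\alpha\bar\sigma$. So the outgoing flux through it is $\alpha\bar\sigma\big(e+2sv\cdot\frac x{|x|}\big)\ge0$. The integral $I$ of $e$ over a time slice of the cone therefore satisfies $\frac{dI}{dt}\le CI/\tau$. On the other hand, homogeneity gives
\[
\frac{dI}{dt}=-\frac{2(\nu+m-1)+d}{r\tau}\,I\,.
\]
For very negative $\nu$ we conclude that $I=0$. Then $\psi$ is constant. Its degree is not zero, so $\psi=0$, a contradiction.

\smallskip
\textbf{Step 4: the transport operator.} By \eqref{eq:Dode}, the equation $\mc D(YG_\nu)=Y\ell^{\nu-r}H$ takes the form
\[
\zeta f'=\frac\zeta W\big((\nu-mU/\zeta)f+g\big),
\]
with $g$ smooth, even and entire in $\nu$. The only singular point is the origin. The coefficient of $f$ there is $(\nu-mU'(0))/\kappa$, which is not constant in $\nu$. Lemma \ref{lem:fuchs}, with $f(0)=-g(0)/(\nu-mU'(0))$, gives a meromorphic family of smooth even solutions. They extend to $\tau=0$ as in Step 1, and we take residues as before.
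\end{proof}

\section{An approximate solution to infinite order}\label{sec:formal}

From now on $\tau$ is given by \eqref{eq:tau}. We work in the region
\[
\mc U=\{T-1\le t\le T,\ z\in M,\ |x|\le x_0\}\setminus(\{T\}\times K)\,.
\]
There $(x,\tau)\in\Omega$, the function $\ell=\ell(x,\tau)$ is smooth and bounded, and
\begin{equation}\label{eq:b}
|b|\le\tau^{1/2}\le\ell^{r/2}.
\end{equation}
We call $f\in C^\infty(\mc U)$ \emph{flat} if each of its space-time derivatives is $O(\ell^N)$ for every $N$. Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\delta=\min\{1-\tfrac r2,\ r-1\}>0\,.
\]

\subsection{Asymptotic expansions}

Let $\mc P^\mu$ be the space of finite sums of terms
\begin{equation}\label{eq:term}
c(z)\,b(z)^J\,F(x,\tau),\qquad c\in C^\infty(M),\quad F\in\mc H^{\mu'},\quad \mu'+\tfrac r2|J|\ge\mu,
\end{equation}
where $J$ is a multi-index. We call $\mu$ the order. Orders add under products. The derivative $\p_t$ lowers the order by $r$, and $\p_{x_i}$ lowers it by $1$. A vector field $Z$ on $M$, acting at fixed $(t,x)$, lowers it only by $r/2$, because
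\begin{equation}\label{eq:Z}
Z(b^JF)=(Zb^J)F+2(b\cdot Zb)\,b^J\p_\tau F\,.
\end{equation}
By \eqref{eq:b} and $r<2$, every $p\in\mc P^\mu$ satisfies
\begin{equation}\label{eq:crude}
|p|\les\ell^{\mu-\eps}\quad\text{for all }\eps>0,\qquad|\nabla_{t,X}^jp|\les\ell^{\mu-1-2j}.
\end{equation}

We write $f\in\mc A^\mu$ if $f\in C^\infty(\mc U)$ and $f\sim\sum_kp_k$, with $p_k\in\mc P^{\mu_k}$ and $\mu\le\mu_k\to\infty$. This means that, for each $N$ and all large $k_0$, the derivatives of $f-\sum_{k\le k_0}p_k$ up to order $N$ are $O(\ell^N)$. For vectors the notation refers to Cartesian components. Let $\nabla_\perp=\sum_ie_i(z)\p_{x_i}$.

\begin{lemma}\label{lem:calc}
The following hold.
\begin{enumerate}
\item $\mc A^\mu\mc A^{\mu'}\subset\mc A^{\mu+\mu'}$ and $\mc A^\mu=\mc P^\mu+\mc A^{\mu+\delta}$. Elements of $\mc A^\mu$ are $O(\ell^{\mu-\eps})$ for all $\eps>0$. Elements of $\bigcap_\mu\mc A^\mu$ are flat.
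\item If $f\in\mc A^\mu$, then $\p_tf\in\mc A^{\mu-r}$, $\nabla_\perp f\in\mc A^{\mu-1}$ and $\nabla f-\nabla_\perp f\in\mc A^{\mu-1+\delta}$.
\item Given $p_k\in\mc P^{\mu_k}$ with $\mu_k\to\infty$, there exists $f\sim\sum_kp_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:crude}, expansions can be multiplied and differentiated term by term. This gives item 1 and the first two claims of item 2.

By Taylor's formula in $x$, a smooth function on the tube belongs to $\mc A^0$. It belongs to $\mc A^1$ if it vanishes on $M$. Choose finitely many vector fields $Z_a$ that span the tangent spaces of $M$. Since $\nabla x_i=e_i$ on $M$,
\[
\nabla-\nabla_\perp=\sum_i(\nabla x_i-e_i)\p_{x_i}+\sum_ac_aZ_a,
\]
with smooth coefficients, of which those in the first sum vanish on $M$. The first sum preserves $\mc A^\mu$. By \eqref{eq:Z}, the second maps it to $\mc A^{\mu-r/2}\subset\mc A^{\mu-1+\delta}$.

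Item 3 is Borel's lemma. We have $|\nabla^j_{t,X}\chi(\ell/\eps)|\les\ell^{-2j}$ uniformly in $\eps$. For large $k$, choose integers $N_k\to\infty$ with $3N_k<\mu_k-1$. By \eqref{eq:crude}, we can choose $\eps_k\to0$ so that the derivatives of $\chi(\ell/\eps_k)p_k$ up to order $N_k$ are at most $2^{-k}\ell^{N_k}$. Each $(1-\chi(\ell/\eps_k))p_k$ is flat. So $f=\sum_k\chi(\ell/\eps_k)p_k$ has the required expansion.
\end{proof}

\subsection{The iteration}

We use Clebsch variables $\Phi=(\phi,\lambda_1,\lambda_2)$. Define
\[
u=\nabla\phi+\omega_0\lambda_1\nabla\lambda_2,\qquad h=-\p_t\phi-\omega_0\lambda_1\p_t\lambda_2-\tfrac12|u|^2,
\]
and the errors
\[
\mc E_0=\p_th+u\cdot\nabla h+2\alpha h\dv u,\qquad\mc E_i=\p_t\lambda_i+u\cdot\nabla\lambda_i\quad(i=1,2)\,.
\]
Where $h>0$, put $\sigma=(2h/\alpha)^{1/2}$. A direct computation gives
\begin{equation}\label{eq:clebsch}
E(u,\sigma)=\Big(\omega_0(\mc E_1\nabla\lambda_2-\mc E_2\nabla\lambda_1),\ \frac{\mc E_0}{\alpha\sigma}\Big).
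\end{equation}
In the irrotational case, which includes all $d\ge3$, we take $\omega_0=0$ and omit everything that involves $\lambda_1,\lambda_2$.

We call $\Phi$ \emph{admissible} if $\phi-\bar\phi\in\mc A^{2-r+\delta}$ and $\lambda_i-\bar\lambda_i\in\mc A^{\kappa+\delta}$. When $d=2$, Lemma \ref{lem:profile} gives
\begin{equation}\label{eq:kappa}
2\kappa>1\ge2-r+\delta,
\end{equation}
so the terms containing $\omega_0$ are of higher order than those containing $\phi$. By \eqref{eq:phibar} and Lemma \ref{lem:calc}, an admissible $\Phi$ satisfies
\begin{equation}\label{eq:uh}
u-\bar u\in\mc A^{1-r+\delta},\qquad h-\bar h\in\mc A^{2-2r+\delta}.
\end{equation}
We let $\mc D$ and $\mc L$ act at fixed $z$, so that $\mc D=\p_t+\bar u\cdot\nabla_\perp$. Both commute with multiplication by functions of $z$.

\begin{lemma}\label{lem:step}
Let $\Phi$ be admissible and $\nu\ge\delta$.
\begin{enumerate}
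\item Adding $\psi\in\mc A^{2-r+\nu}$ to $\phi$ changes $\mc E_0$ by $-\mc L\psi$ modulo $\mc A^{2-3r+\nu+\delta}$. It changes $\mc E_1,\mc E_2$ by elements of $\mc A^{\kappa-r+\nu}$.
\item Adding $\psi_i\in\mc A^{\kappa+\nu}$ to $\lambda_i$, for $i=1,2$, changes $\mc E_i$ by $\mc D\psi_i$ modulo $\mc A^{\kappa-r+\nu+\delta}$. It changes $\mc E_0$ by an element of $\mc A^{2-3r+\nu+\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case 1, $u$ changes by $\nabla\psi$, which equals $\nabla_\perp\psi$ modulo $\mc A^{1-r+\nu+\delta}$. The change of $h$ is
\[
-\p_t\psi-u\cdot\nabla\psi-\tfrac12|\nabla\psi|^2,
\]
which equals $-\mc D\psi$ modulo $\mc A^{2-2r+\nu+\delta}$. Insert these in $\mc E_0$. Replacing $(u,h,\nabla)$ by $(\bar u,\bar h,\nabla_\perp)$ costs a term whose order is higher by $\delta$. Terms quadratic in the changes have order higher by $\nu\ge\delta$. What remains is
\[
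-\mc D^2\psi+\nabla_\perp\psi\cdot\nabla_\perp\bar h-2\alpha(\mc D\psi)\,\nabla_\perp\cdot\bar u+2\alpha\bar h\Delta_x\psi=-\mc L\psi\,.
\]
The change of $\mc E_i$ is $\nabla\psi\cdot\nabla\lambda_i\in\mc A^{\kappa-r+\nu}$.

In case 2, \eqref{eq:kappa} shows that $u$ changes by an element of $\mc A^{1-r+\nu+\delta}$, and $h$ by an element of $\mc A^{2-2r+\nu+\delta}$. Both claims follow from this and \eqref{eq:uh}.
\end{proof}

\begin{proposition}\label{prop:formal}
There is an admissible $\Phi$ whose errors are flat.
\end{proposition}

\begin{proof}
We construct admissible $\Phi_k$, for $k\ge1$, whose errors satisfy
\begin{equation}\label{eq:ind}
\mc E_0\in\mc A^{2-3r+k\delta},\qquad\mc E_1,\mc E_2\in\mc A^{\kappa-r+k\delta}.
\end{equation}
The choice $\Phi_1=(\bar\phi,\bar\lambda_1,\bar\lambda_2)$ works, by \eqref{eq:uh}, \eqref{eq:labels} and the equations for the profile.

Assume \eqref{eq:ind}. Modulo $\mc A^{2-3r+(k+1)\delta}$, the error $\mc E_0$ is a finite sum $p\in\mc P^{2-3r+k\delta}$ of terms \eqref{eq:term}. Apply Proposition \ref{prop:onto} to each factor $F$. We obtain $\psi\in\mc P^{2-r+k\delta}$ with $\mc L\psi=p$, and add it to $\phi$. By Lemma \ref{lem:step}, $\mc E_0$ now satisfies \eqref{eq:ind} with $k+1$, while $\mc E_1,\mc E_2$ still satisfy it with $k$.

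In the same way we find $\psi_i\in\mc P^{\kappa+k\delta}$ with $\mc E_i+\mc D\psi_i\in\mc A^{\kappa-r+(k+1)\delta}$. Adding them to $\lambda_i$ gives $\Phi_{k+1}$.

Let $\Phi$ be an asymptotic sum of $\Phi_1$ and all the corrections, given by Lemma \ref{lem:calc}. For each $k$, the difference $\Phi-\Phi_k$ is covered by Lemma \ref{lem:step} with $\nu=k\delta$. So the errors of $\Phi$ satisfy \eqref{eq:ind} for every $k$, and they are flat.
\end{proof}

\subsection{Localization}

Take $\Phi$ from Proposition \ref{prop:formal}. Since $\bar h\approx\ell^{2-2r}$, \eqref{eq:uh} gives $\ell_0\in(0,x_0/4)$ such that $h\ge\bar h/2$ when $\ell\le3\ell_0$. With $\chi_0=\chi(\ell/\ell_0)$, define $V_a=(u_a,\sigma_a)$ by
\[
u_a=\nabla(\chi_0\phi)+\omega_0\chi_0\lambda_1\nabla\lambda_2,\qquad\sigma_a=\chi_0\,(2h/\alpha)^{1/2}+(1-\chi_0)/\alpha\,.
\]
Extend it by $(0,1/\alpha)$ outside the tube. Then $V_a$ is smooth on $([T-1,T]\times\R^n)\setminus(\{T\}\times K)$, and $\inf\sigma_a>0$.

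By \eqref{eq:uh} and Lemma \ref{lem:calc}, $\nabla^ku$ and $\nabla^kh$ differ from $\nabla_\perp^k\bar u$ and $\nabla_\perp^k\bar h$ by terms whose order is higher by $\delta$. Hence, in the tube,
\begin{equation}\label{eq:Va}
|V_a-(\bar u,\bar\sigma)|\les\ell^{1-r+\delta/2},\qquad|\nabla^kV_a|\les\ell^{1-r-k}.
\end{equation}
By \eqref{eq:clebsch}, the error $F_a=E(V_a)$ is flat. It vanishes outside the tube.

If $d=2$, the vorticity of $u_a$ in the region $\ell\le\ell_0$ is $\omega_0\nabla\lambda_1\wedge\nabla\lambda_2$. By \eqref{eq:labels} and $\bar\rho\approx\ell^{2\kappa-2}$,
\begin{equation}\label{eq:vorta}
|\nabla\lambda_1\wedge\nabla\lambda_2-\bar\rho\,e_1\wedge e_2|\les\ell^{\delta/2}\bar\rho\,.
\end{equation}

\section{Proof of Theorems \ref{th:general} and \ref{th:3D}}\label{sec:exact}

We look for a solution $V=V_a+w$. The remainder must satisfy
\begin{equation}\label{eq:w}
\p_tw+\sum_jA_j(V_a+w)\p_jw=-F_a-\sum_jA_j(w)\p_jV_a\,.
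\end{equation}

\subsection{A weighted energy estimate}

Choose $g\in C^1(\R^n)$ equal to $|x|^r+|b(z)|^2$ for $|x|\le x_0/2$, positive off $K$, and constant outside the tube. Let $D=T-t+g$. In the tube $D\approx\ell^r$. By \eqref{eq:Va} and $1<r<2$, we have on all of $\R^n$
\begin{equation}\label{eq:D}
|\nabla^kV_a|\les D^{-1-\frac{k-1}r},\qquad|\nabla g|\les D^{1-\frac1r},\qquad|\nabla^kF_a|\les D^N\qquad(k,N\ge0)\,.
\end{equation}
In particular $|\nabla g|(1+|V_a|)$ is bounded. So we can fix $\eps\in(0,1)$ such that $\eps g\le\frac12$ and the weight
\[
\Lambda=T-t+\eps g
\]
satisfies, in operator norm,
\begin{equation}\label{eq:spacelike}
\Big|\sum_j\p_j\Lambda\,A_j(V_a+w)\Big|\le\frac12\qquad\text{whenever }|w|\le1\,.
\end{equation}
We only consider $T-\frac12\le t<T$. Then $\eps D\le\Lambda\le\min\{D,1\}$. For an integer $s\ge1$ and $N\ge4s$, put $N_k=N-2k/r$ and
\[
\mc I_{s,N}=\sum_{|\beta|\le s}\int\Lambda^{-N_{|\beta|}}|\p^\beta w|^2,\qquad\mc J_{s,N}=\sum_{|\beta|\le s}\int\Lambda^{-N_{|\beta|}-1}|\p^\beta w|^2.
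\]
Note that $N_k\ge N/2$ for $k\le s$, and that $\|w\|_{H^s}^2\le\mc I_{s,N}\le\mc J_{s,N}$.

\begin{lemma}\label{lem:energy}
Let $w$ be an $H^\infty$ solution of \eqref{eq:w} with $|w|\le1$. Let $M_s$ be the supremum of its spatial derivatives of order at most $\frac{s+1}2$. Then
\[
-\frac d{dt}\mc I_{s,N}\le\Big(-\frac N4+C_s(1+M_s)\Big)\mc J_{s,N}+C_{s,N}\,,
\]
where $C_s$ does not depend on $N$.
\end{lemma}

\begin{proof}
Let $|\beta|=k\le s$, $v=\p^\beta w$ and $A_j=A_j(V_a+w)$. Then $\p_tv+\sum_jA_j\p_jv=-\p^\beta F_a-R$, where
\[
|R|\les\sum_{l=0}^{k}|\nabla^{k+1-l}V_a||\nabla^lw|+\sum_{l=1}^k|\nabla^{k+1-l}w||\nabla^lw|\,.
\]
In each term of the second sum, one factor is at most $M_s$ and the other has at most $k$ derivatives. By \eqref{eq:D} and $\Lambda\le\min\{D,1\}$,
\begin{equation}\label{eq:R}
|R|+\sum_j|\p_jA_j||v|\le C_s(1+M_s)\sum_{l=0}^k\Lambda^{-1-\frac{k-l}r}|\nabla^lw|\,.
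\end{equation}
The $A_j$ are symmetric and $\p_t\Lambda=-1$. Integration by parts gives
\begin{align*}
-\frac d{dt}\int\Lambda^{-N_k}|v|^2={}&-N_k\int\Lambda^{-N_k-1}\,v\cdot\Big(\mathrm{Id}-\sum_j\p_j\Lambda\,A_j\Big)v\\
&+\int\Lambda^{-N_k}\,v\cdot\Big(2R-\sum_j(\p_jA_j)v\Big)+2\int\Lambda^{-N_k}\,v\cdot\p^\beta F_a\,.
\end{align*}
By \eqref{eq:spacelike}, the first term is at most $-\frac N4\int\Lambda^{-N_k-1}|v|^2$. Since $N_k+\frac{k-l}r=\frac12(N_k+N_l)$, \eqref{eq:R} and the Cauchy--Schwarz inequality bound the second term by $C_s(1+M_s)\mc J_{s,N}$. The third is at most
\[
\mc J_{s,N}+\int\Lambda^{-N_k}|\p^\beta F_a|^2.
\]
The last integral is bounded, by \eqref{eq:D} and the compact support of $F_a$. Summing over $\beta$ proves the lemma.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem \ref{th:general}]
Take $T_i\uparrow T$. The function $V_a(T_i)$ is smooth and constant outside a compact set. Solve \eqref{eq:sym} backwards from this datum, and write the solution as $V_a+w_i$, so that $w_i(T_i)=0$.

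Let $s_0=n+5$. The solution exists, and $w_i\in H^\infty$, as long as $\|w_i\|_{H^{s_0}}$ stays bounded \cite{Majda}. By Sobolev embedding,
\begin{equation}\label{eq:sob}
M_s\les\|w_i\|_{H^{s-1}}\qquad\text{for }s\ge s_0\,.
\end{equation}
Choose $c_0>0$ such that $\|w\|_{H^{s_0}}\le c_0$ implies $M_{s_0}\le\min\{1,\frac12\inf\sigma_a\}$. As long as $\|w_i\|_{H^{s_0}}\le c_0$, Lemma \ref{lem:energy} with a fixed large $N$ gives
\[
\|w_i(t)\|^2_{H^{s_0}}\le C(T_i-t)\,.
\]
By continuity, there is $t_0\in(0,\frac12)$, independent of $i$, such that $w_i$ exists on $[T-t_0,T_i]$ and $\|w_i\|_{H^{s_0}}\le c_0$ there.

Now induct on $s>s_0$. By \eqref{eq:sob}, $M_s$ is bounded uniformly in $i$. Taking $N$ large in terms of $s$, Lemma \ref{lem:energy} bounds $\|w_i\|_{H^s}$ uniformly in $i$, on the same time interval.

The equation controls time derivatives away from $t=T$. So a subsequence converges in $C^\infty_{\rm loc}([T-t_0,T)\times\R^n)$ to a solution $w$ of \eqref{eq:w}. All spatial derivatives of $w$ are bounded. Near a point $(T,X)$ with $X\notin K$, the coefficients of \eqref{eq:w} are smooth. All time derivatives of $w$ are therefore bounded there, and $w$ extends smoothly to $t=T$. Translating time, we may assume $t_0=T$.

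The solution $V=V_a+w$ has $\sigma\ge\frac12\inf\sigma_a>0$. The constant state $(0,1/\alpha)$ has sound speed one. By finite speed of propagation, each $V_a+w_i$, and hence $V$, equals this state outside a fixed ball. If $\omega_0=0$, then $u_a(T_i)$ is a gradient, so each $V_a+w_i$ is irrotational, and so is $V$.

Finally, $w$ and $\nabla w$ are bounded, while $\bar\sigma\approx\ell^{1-r}$ and $\bar\rho\approx\ell^{-(r-1)/\alpha}$. So \eqref{eq:Va} and \eqref{eq:vorta} give \eqref{eq:asym} and \eqref{eq:vort}, with $\delta_0=\min\{\frac\delta2,\frac{r-1}\alpha\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3D}]
A link $M\subset\R^3$ has trivial normal bundle, and every closed $K\subset M$ is the zero set of a smooth function $b$. Apply Theorem \ref{th:general} with $d=2$ and $\omega_0=1$. At $p\in K$ we have $x=0$ and $\tau=T-t$, so \eqref{eq:asym} and \eqref{eq:vort} give the rates for $\rho$ and $\curl u$. Since $U'(0)=\kappa-1\ne0$, the function $U$ is not identically zero. By \eqref{eq:asym}, $u$ is unbounded near $(T,p)$.
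\end{proof}

\section{Proof of Theorem \ref{th:upper} and Corollary \ref{cor:dim}}\label{sec:upper}

In this section $\tau=T-t$.

\subsection{There are no planar profiles}

\begin{lemma}\label{lem:planar}
The profile $Q$ at any $p\in\Sigma$ satisfies $\dim L(Q)\le n-2$.
\end{lemma}

\begin{proof}
As $\theta\to0$, the solutions $\theta^{r-1}V(T-\theta^r\tau,p+\theta x)$ converge locally uniformly in $\{\tau>0\}$ to
\[
(u^*,\sigma^*)=\tau^{\frac1r-1}Q(x/\tau^{1/r})\,.
\]
The limit is a weak solution of \eqref{eq:euler}. It is $C^1$ with positive density, so it solves \eqref{eq:sym}.

Suppose that $\dim L(Q)\ge n-1$. After a rotation, $Q$ depends only on $y_1$. Then $u_1^*\pm\sigma^*$ is constant along the curves $\frac{dx_1}{dt}=u_1^*\pm\alpha\sigma^*$. In the variable $y_1=x_1/\tau^{1/r}$, these curves satisfy
\[
\frac{dy_1}{d\log\tau}=-\frac{y_1}r-(Q_{u,1}\pm\alpha Q_\sigma)(y_1)\,.
\]
Since $Q$ is sublinear, $y_1$ stays bounded as $\tau\to\infty$. Since $r>1$, the quantity $u_1^*\pm\sigma^*$ tends to zero along each curve, and so it vanishes identically. Using both signs gives $\sigma^*=0$, a contradiction.
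\end{proof}

\subsection{Two centers force a translation symmetry}

The exponent may vary from point to point, so we rescale in a way that does not refer to it. For $p\in\Sigma$, let
\[
R_p(\tau)=\tau\,\sigma(T-\tau,p),\qquad V_{p,\tau}(y)=\frac{V(T-\tau,p+R_p(\tau)y)}{\sigma(T-\tau,p)}\,.
\]
As $\tau\to0$, we have $R_p(\tau)\to0$, and $V_{p,\tau}$ converges locally uniformly to
\[
P_p(y)=\frac{Q(Q_\sigma(0)y)}{Q_\sigma(0)}\,.
\]
Note that $L(P_p)=L(Q)$. Suppose that $q=p+R_p(\tau)e$ also lies in $\Sigma$, and let $s$ be the $\sigma$-component of $V_{p,\tau}(e)$. Then $R_q(\tau)=sR_p(\tau)$, and
\begin{equation}\label{eq:two}
V_{p,\tau}(e+sy)=s\,V_{q,\tau}(y)\qquad\text{for all }y\,.
\end{equation}

Give $C(\R^n;\R^{n+1})$ a metric that induces locally uniform convergence. This space is separable. For $P$ in it, $\eps>0$ and an integer $j>1/T$, put
\[
\Sigma(P,\eps,j)=\{p\in\Sigma:\ \operatorname{dist}(V_{p,\tau},P)<\eps\ \text{ for all }0<\tau\le1/j\}\,.
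\]

\begin{lemma}\label{lem:cone}
Let $P$ be one of the functions $P_p$. There is $\eps(P)>0$ with the following property. For every $j$, if $p,q\in\Sigma(P,\eps(P),j)$ and $|p-q|\le R_p(1/j)$, then
\[
\operatorname{dist}(q-p,L(P))\le\tfrac12|q-p|\,.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $p_i,q_i,j_i$ with $\eps_i\to0$. We may assume that $(q_i-p_i)/|q_i-p_i|$ converges to a vector $e\notin L(P)$.

Fix $\theta\ge1$. By continuity there are $\tau_i\le1/j_i$ with $R_{p_i}(\tau_i)=|q_i-p_i|/\theta$. Both $V_{p_i,\tau_i}$ and $V_{q_i,\tau_i}$ converge to $P$. Passing to the limit in \eqref{eq:two} gives
\[
P(\theta e+sy)=sP(y)\quad\text{for all }y,\qquad s=P_\sigma(\theta e)>0\,.
\]
If $s\ne1$, evaluate this at the fixed point $y=\theta e/(1-s)$. We get $P_\sigma(y)=0$, which is impossible. So $s=1$, and $P$ is invariant under translation by $\theta e$. This holds for all $\theta\ge1$ and, by taking differences, for all real $\theta$. Hence $e\in L(P)$, a contradiction.
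\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Lemma \ref{lem:planar} gives $\Sigma=\Sigma_{n-2}$. By separability, the set $\{P_p:p\in\Sigma_k\}$ is covered by countably many open balls, each with center $P$ in that set and radius $\eps(P)$. So $\Sigma_k$ is covered by countably many sets $\Sigma(P,\eps(P),j)$ with $\dim L(P)\le k$.

Cover each of these by countably many subsets such that, for some integer $l$, the subset has diameter at most $1/l$ and $R_p(1/j)\ge1/l$ on it. Lemma \ref{lem:cone} applies to any two points of such a subset. The subset is therefore the graph of a Lipschitz function on part of $L(P)$, and this function extends to all of $L(P)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
The upper bound is Theorem \ref{th:upper}. We check that the solutions of Theorem \ref{th:general} have $\Sigma=K$. They are smooth up to time $T$ away from $K$, so $\Sigma\subset K$.

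Let $p\in K$ and $X=p+\tau^{1/r}y$ with $y$ bounded. Since $r<2$,
\[
|b(z)|^2=O(\tau^{2/r})=o(\tau),\qquad x_i=\tau^{1/r}\,y\cdot e_i(p)+O(\tau^{2/r})\,.
\]
By \eqref{eq:asym}, the limit in Definition \ref{def:point} exists. It is $1/r$ times the radial profile, evaluated on the normal part of $y$. This function is bounded, so $p\in\Sigma$.

Finally, let $K$ be any nonempty compact subset of $\R^{n-d}\times\{0\}$. It lies in the flat face of some smooth closed hypersurface $M$ of $\R^{n-d+1}\times\{0\}$, and such an $M$ has trivial normal bundle in $\R^n$. Compact subsets of $\R^{n-d}$ have every Hausdorff dimension in $[0,n-d]$. Taking $d=2$ proves the first claim. Taking $d=3$, with the profiles of \cite{BCG}, proves the second.
\end{proof}

\appendix
\section{An auxiliary lemma}\label{sec:aux}

\begin{lemma}\label{lem:fuchs}
Let $I$ be a compact interval containing $0$. Let the matrix $A(y,\nu)$ and the vector $g(y,\nu)$ be entire functions of $\nu$ with values in $C^\infty(I)$. Assume that, for each integer $j\ge1$, $\det(j-A(0,\nu))$ is not identically zero. Let $v_0(\nu)$ be meromorphic, with $A(0,\nu)v_0+g(0,\nu)=0$. Then the problem
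\[
yv'=Av+g,\qquad v(0)=v_0,
\]
has a solution that is meromorphic in $\nu$ with values in $C^\infty(I)$. For $\nu$ outside a discrete set, it is the only smooth solution.
\end{lemma}

\begin{proof}
Restrict $\nu$ to a disc, and take an integer $N>2\sup|A|$. The Taylor coefficients $v_j$ of a smooth solution satisfy equations whose left-hand side is $(j-A(0,\nu))v_j$ and whose right-hand side involves only earlier coefficients. So $v_1,\dots,v_{N-1}$ are determined, and they are meromorphic in $\nu$.

Write $v=\sum_{j<N}v_jy^j+y^NR$. The equation becomes $yR'+NR=AR+\tilde g$, where $\tilde g$ is smooth in $y$ and meromorphic in $\nu$. For smooth $R$ this is equivalent to
\[
R=\mc K(AR+\tilde g),\qquad\mc Kf(y)=\int_0^1\theta^{N-1}f(\theta y)\,d\theta\,.
\]
We have $\|(\mc Kf)^{(i)}\|_\infty\le\frac1N\|f^{(i)}\|_\infty$ for every $i$. So, for each $k$ and small $\eps>0$, the map $R\mapsto\mc K(AR)$ has norm at most $\frac34$ for the norm $\sum_{i\le k}\eps^i\|R^{(i)}\|_\infty$, uniformly on the disc. The Neumann series therefore converges in every $C^k(I)$. It gives a unique solution, which is smooth in $y$ and meromorphic in $\nu$. By uniqueness, the solutions obtained on different discs agree.
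\end{proof}

\end{document}
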